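\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\re}{Re}

\title{The zeta function of sparse random digraphs, their determinants and limiting spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the eigenvalue distribution of a random directed graph with prescribed bounded degrees, all at least two, converges to the Brown measure of its limiting tree. The same holds for random lifts of any weighted digraph. For regular digraphs this is the oriented Kesten--McKay law conjectured by Bordenave and Chafa\"i. We work with the spectral zeta function of the shifted adjacency matrix, whose values at negative integers converge for local reasons, and we extend this convergence past $s=0$. The main step is a polynomial lower bound on the least singular value.
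\end{abstract}

\section{Introduction}

In 1959, Kesten \cite{Kes59} found the spectral measure of the regular tree by counting closed walks. McKay \cite{McK81} later showed that the same measure describes the eigenvalues of a large random regular graph. Such a graph has few short cycles, and a compactly supported measure on the line is determined by its moments.

For directed graphs the eigenvalues are complex and this argument fails. Bordenave and Chafa\"i \cite{BC12} conjectured that, for fixed $d$, the eigenvalue distribution of a uniform digraph with all in- and out-degrees equal to $d$ tends to the \emph{oriented Kesten--McKay law}, of density
\begin{equation}\label{eq:OKM}
\frac1\pi\,\frac{d^2(d-1)}{(d^2-|z|^2)^2}\qquad\text{on the disc }|z|\le\sqrt d.
\end{equation}
We prove this as a special case of a theorem for irregular and weighted digraphs.

\subsection*{Spectral zeta function of a random digraph}

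Fix a finite set of \emph{colours} $c$, with weights $a_c\in\CC\setminus\{0\}$, and a finite set of \emph{types} $t$. A vertex of type $t$ carries $d_t^-(c)$ incoming and $d_t^+(c)$ outgoing half-edges of colour $c$. Give types to $n$ vertices so that each colour has as many incoming as outgoing half-edges. Match these uniformly at random, independently for each colour. Let $A$ be the $n\times n$ matrix whose entry $A_{xy}$ is the total weight of the arrows $x\to y$. We assume:
\begin{enumerate}[label=(H\arabic*)]
\item every type has at least two incoming and at least two outgoing half-edges;
\item the proportion of type $t$ tends to $\pi_t$, and $m_c:=\sum_t\pi_td_t^\pm(c)>0$ for all $c$;
\item the non-negative matrix $Q_{cc'}:=\sum_t\pi_td_t^-(c)d_t^+(c')$ is irreducible.
\end{enumerate}
Let $\cE$ be the finite set consisting of $0$ and the eigenvalues of $M_{cc'}:=Q_{cc'}a_{c'}/m_c$.

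One colour of weight $1$ gives the directed configuration model. It is simple with probability bounded below, and is then uniform among digraphs with the given degrees. One type, with one incoming and one outgoing half-edge of each colour, gives a sum $\sum_c a_cP_c$ of independent uniform permutation matrices.

Let $\sigma_1\ge\dots\ge\sigma_n$ be the singular values of $A-z$. The spectral zeta function of $(A-z)^*(A-z)$ is
\[
\zeta_{n,z}(s):=\frac1n\sum_i\sigma_i^{-2s},\qquad\text{so that}\qquad \zeta_{n,z}'(0)=-\frac2n\log|\det(A-z)|.
\]
The digraph converges locally to a random tree, with adjacency operator $\mathsf A$. Section~\ref{sec:tree} recalls its zeta function $\zeta_z$ and its Brown measure $\mu_{\mathsf A}$.

For the undirected regular tree, M\"uller \cite{Mu26} showed that the values of the spectral zeta function at negative integers, which count closed walks, govern the values on the other side of the origin through the resolvent. His argument needs a spectral gap, and there is none when $z$ lies in the spectrum of $\mathsf A$. On the regular tree, the quadratic equations for the resolvent still lead from the walk counts to $\zeta_z'(0)$. Most of our work goes into bounding the small singular values for the finite digraph.

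\subsection*{Main results}

\begin{theorem}\label{thm:law}
The empirical distribution of the eigenvalues of $A$ converges weakly in probability to $\mu_{\mathsf A}$. In particular, for every $d\ge2$, the law \eqref{eq:OKM} is the limit both for the uniform $d$-regular digraph and for the sum of $d$ independent uniform permutation matrices.
\end{theorem}

This follows from the convergence of the zeta functions near $s=0$.

\begin{theorem}\label{thm:zeta}
For every $z\notin\cE$ there is $s_0>0$ such that $\zeta_{n,z}\to\zeta_z$ in probability, uniformly on compact subsets of $\{\re s<s_0\}$.
\end{theorem}

The substitute for the spectral gap is the next estimate. Write $N(\eta):=\#\{i:\sigma_i\le\eta\}$.

\begin{theorem}\label{thm:sing}
For every $z\notin\cE$ there are $C,\theta>0$ such that
\begin{enumerate}[label=(\roman*)]
\item $\PP(\sigma_n\le n^{-C})\to0$;
\item $\EE N(\eta)\le C(\eta^\theta n+\sqrt n)$ for all $n$ and all $\eta>0$.
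\end{enumerate}
\end{theorem}

A \emph{random lift} of a finite weighted digraph replaces each vertex by $n$ vertices, and each arrow by an independent uniform perfect matching of the same weight. For lifts, no condition on degrees or connectivity is needed.

\begin{corollary}\label{cor:lift}
The conclusion of Theorem~\ref{thm:law} holds for the random lifts of any finite weighted digraph.
\end{corollary}

In the regular case we can also reach $z=0$.

\begin{corollary}\label{cor:det}
Let $d\ge3$, and let $A$ be a sum of $d$ independent uniform permutation matrices, or the adjacency matrix of a uniform $d$-regular digraph. Then $\|A^{-1}\|\le n^{C(d)}$ with probability tending to one, and in probability
\[
|\det A|^{2/n}\longrightarrow \frac{(d-1)^{d-1}}{d^{\,d-2}}.
\]
\end{corollary}

\subsection*{The connection with the circular law and $d\to\infty$}

The law \eqref{eq:OKM} is the Brown measure of a sum of $d$ free Haar unitaries \cite{HL00}. It is known to be the limit for sums of Haar unitary or orthogonal matrices \cite{BD13}. After rescaling, it tends to the circular law as $d\to\infty$. The circular law for regular digraphs and sums of permutations was proved for $d$ at least a power of $\log n$ in \cite{Co19,BCZ18}, and for regular digraphs with arbitrarily slowly growing $d$ in \cite{LLTTY21}.

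For fixed $d$ the obstacle has been the least singular value. The polynomial bound of \cite{LLTTY19} allows a failure probability of order $d^{-1/2}\log^2d$, which does not decay with $n$. Huang \cite{Hu21} and M\'esz\'aros \cite{Me20} proved invertibility at $z=0$ by counting modulo primes, which gives no polynomial bound on the inverse. Adhikari and Dembo \cite{AD23} reduced the conjecture to a least singular value estimate. Sah, Sahasrabudhe and Sawhney \cite{SSS23} obtained a limiting law for matrices with independent Bernoulli$(d/n)$ entries, using independence and vertices of large degree. Neither is available here. We know of no earlier proof of Theorem~\ref{thm:law}, although this account may miss very recent preprints.

Several tools are borrowed. The passage from determinants to eigenvalues is Girko's method; see \cite{BC12}. Lemma~\ref{lem:typical}(c) is a version of the entropy inequalities in \cite{Bo10,BS19}, and the idea of applying them to almost eigenvectors is due to Backhausz and Szegedy \cite{BS19}. Lemma~\ref{lem:tail} and the use of well-spread orthonormal vectors follow ideas from \cite{LLTTY19,LLTTY21,SSS23}. Resampling by switchings appears in \cite{BKY17}, and our decoupling is of the kind used in \cite{CTV06}.

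\subsection*{Further perspectives}

The proof uses compactness and gives no rate for the probability in Theorem~\ref{thm:sing}(i). It also uses that a switching has rank one. It therefore does not cover polynomials in which a permutation matrix occurs several times.

\section{The resolvent and the spectral zeta function on the tree}\label{sec:tree}

In this section we describe the limit and compute it in the regular case.

\subsection{The values at negative integers}

Put $w_{ct}:=\pi_td_t^-(c)/m_c$. The limiting tree has a root of type $t$ with probability $\pi_t$. Each free outgoing half-edge of colour $c$ is attached to a new vertex, of type $t$ with probability $w_{ct}$. Incoming half-edges are treated symmetrically. This tree is unimodular, so the expected diagonal entry at the root is a trace \cite{AL07}.

Let $\nu_z$ be the spectral measure of $|\mathsf A-z|$ for this trace, and set $\zeta_z(s):=\int\sigma^{-2s}\dd\nu_z(\sigma)$. The \emph{Brown measure} \cite{Br86} is the probability measure on $\CC$ determined by
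\begin{equation}\label{eq:brown}
\int\log|z-w|\dd\mu_{\mathsf A}(w)=\int\log\sigma\dd\nu_z(\sigma)\qquad(z\in\CC).
\end{equation}

For an integer $k\ge0$, the value $\zeta_{n,z}(-k)$ is the average over the vertices of a bounded function of the ball of radius $2k$. The balls around two uniform vertices can be coupled with those of two independent copies of the tree, with failure probability $o(1)$. Hence $\zeta_{n,z}(-k)\to\zeta_z(-k)$ in probability. Since $\|A\|$ is bounded,
\begin{equation}\label{eq:local}
\nu_{n,z}:=\frac1n\sum_i\delta_{\sigma_i}\longrightarrow\nu_z\quad\text{weakly in probability.}
\end{equation}

\subsection{An explicit formula in the regular case}

The following formula is known from free probability \cite{HL00}. We derive it by following the generating function of the values $\zeta_z(-k)$ from infinity to the origin.

\begin{proposition}\label{prop:tree}
Suppose that all in- and out-degrees equal $d$ and all weights equal $1$. For $r=|z|^2>0$,
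\[
\int\log\sigma^2\dd\nu_z(\sigma)=
\begin{cases}
\log d+(d-1)\log\dfrac{d(d-1)}{d^2-r}&\text{if }r<d,\\[2mm]
\log r&\text{if }r\ge d.
\end{cases}
\]
Consequently $\mu_{\mathsf A}$ is the law \eqref{eq:OKM}.
\end{proposition}

\begin{proof}
The rows and columns of $\mathsf A-z$ are the vertices of a $(d+1)$-regular tree. After a diagonal unitary conjugation, each vertex meets one edge of weight $|z|$ and $d$ edges of weight $1$. Let $\mathsf H$ be the self-adjoint adjacency operator of this weighted tree. For $\eta>0$, the diagonal entry of $(\eta+i\mathsf H)^{-1}$ is
\[
g(\eta)=\int\frac{\eta}{\eta^2+\sigma^2}\dd\nu_z(\sigma),
\]
which expands at infinity as $\sum_k(-1)^k\zeta_z(-k)\eta^{-2k-1}$.

Let $g_0>0$ and $g_1>0$ be the same entry after deleting, at the root, an edge of the first or second kind. Schur's complement formula gives
\[
g^{-1}=\eta+rg_0+d\,g_1=g_0^{-1}+rg_0=g_1^{-1}+g_1.
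\]
With $x_0:=rg_0g$ and $x_1:=g_1g$, this reads
\begin{equation}\label{eq:quad}
x_0(1-x_0)=rg^2,\qquad x_1(1-x_1)=g^2,\qquad x_0+d\,x_1=1-\eta g.
\end{equation}
We claim that
\begin{equation}\label{eq:bethe}
\int\log(\eta^2+\sigma^2)\dd\nu_z=-2\log g+\log(1-x_0)+d\log(1-x_1).
\end{equation}
Both sides are $2\log\eta+o(1)$ at infinity. Differentiating \eqref{eq:quad} gives $x_i'/(1-x_i)=2x_i'-2x_ig'/g$. So the right side has derivative $-2\eta g'+2(\eta g)'=2g$, as does the left side.

By \eqref{eq:quad}, the right side of \eqref{eq:bethe} equals $(d-1)\log(1-x_1)+\log\frac{1-x_0}{x_1}$, and
\[
\frac{1-x_0}{x_1}=d+\frac{\eta g}{x_1}=\frac{r(1-x_1)}{x_0}.
\]
Let $\eta\to0$ along a sequence on which $x_1\to x\in[0,1/d]$. Since $g\le1/2$, we have $x_0\to1-d\,x$. If $x=0$, the displayed ratio tends to $r$, and so $r\ge d$. If $x>0$, it tends to $d$, and $d(1-d\,x)=r(1-x)$. This forces $r<d$ and $1-x=d(d-1)/(d^2-r)$. The formula follows.

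The two expressions agree to first order at $r=d$. Applying $\frac1{4\pi}$ times the Laplacian in $z$ gives \eqref{eq:OKM}.
\end{proof}

\section{Typical digraphs and their almost eigenvectors}

Here we isolate three properties of the random digraph and state what they imply for vectors almost annihilated by $X:=A-z$. Let $D$ bound all in- and out-degrees. Let $n_t$ be the number of vertices of type $t$, and $n_c$ the number of arrows of colour $c$.

Reversing all arrows preserves (H1)--(H3) and replaces $M$ by a matrix similar to its transpose. Every statement about $X$ therefore has a counterpart for $X^T$, with the same set $\cE$.

Given a labelling of the arrows, let $H_c$ be the entropy of the label of a uniform arrow of colour $c$. Let $H_t$ be the entropy of the list of labels on the half-edges, in a fixed order, of a uniform vertex of type $t$. Call a vertex \emph{regular} if the ball of radius $14$ around it, in the underlying undirected multigraph, is a tree.

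\begin{lemma}\label{lem:typical}
There are $\delta_0\in(0,1/2)$ and $L_n\to\infty$ such that, with probability tending to one:
\begin{enumerate}[label=(\alph*)]
\item every set of $k\le\delta_0n$ vertices spans at most $8k/7$ arrows;
\item all but $\sqrt n$ vertices are regular;
\item every labelling with at most $L_n$ labels satisfies $\sum_tn_tH_t\ge\sum_cn_cH_c-n/L_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), choose the set and $\lfloor8k/7\rfloor+1$ of its outgoing half-edges. For small $\delta_0$, each is matched into the set with conditional probability at most $Ck/n\le1$. The failure probability is at most
\[
\sum_{k\le\delta_0n}(en/k)^k\,2^{Dk}\,(Ck/n)^{8k/7},
\]
which is $o(1)$ for small $\delta_0$. Part (b) holds because the expected number of cycles of bounded length is bounded.

For (c), fix the number $L$ of labels. There are polynomially many choices for the empirical laws of the lists. Each is realised by at most $\exp(\sum_tn_tH_t)$ labellings of the half-edges. The probability that the matching of colour $c$ pairs only equal labels is zero or the reciprocal of a multinomial coefficient. It is therefore at most $(n_c+1)^Le^{-n_cH_c}$. So the inequality with error $n/L$ fails with probability at most $n^{O(1)}e^{-n/L}$. Now let $L$ grow slowly with $n$.
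\end{proof}

We call such a digraph \emph{typical}. Fix a compact set $K\subset\CC\setminus\cE$ and put $\delta:=\delta_0/(D+1)$. For $v\in\CC^n$, let $v_1^*\ge\dots\ge v_n^*$ be the moduli of its coordinates. Define its \emph{level} by $\ell(v):=v^*_{\lceil\delta n\rceil}$.

\begin{lemma}\label{lem:tail}
There is $\beta\ge1$ with the following property. Let the digraph be typical, let $z\in K$, and suppose that $|(Xv)_x|\le b$ for all $x$ outside a set $B$. Then
\[
v_j^*\le(n/j)^\beta\,(\ell(v)+b)
\]
for all indices $j\ge4|B|$. If $B$ consists of at most two regular vertices, this holds for all $j$.
\end{lemma}

\begin{proof}
The row $x$ of $Xv$ has one diagonal term and one term for each arrow leaving $x$. Let $S$ be the set of the $j<\delta n$ largest coordinates. Call a row \emph{private} if exactly one of its terms involves a coordinate in $S$.

Let $e\ge2j$ arrows end in $S$, of which $e_S$ start in $S$. Let $T$ be the set of their tails outside $S$. By (a), $j+|T|\ge7e/8$. At least $2|T|-(e-e_S)$ rows in $T$ are private, and so are at least $j-e_S$ rows in $S$. The total is at least $3e/4-j\ge j/2$. If $j\ge4|B|$, at least $j/4$ private rows lie outside $B$.

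Suppose instead that $j\le7$ and that $B$ consists of at most two regular vertices. Form the bipartite graph of rows and coordinates whose edges are the terms involving $S$. If it avoids the rows in $B$, all private rows lie outside $B$. Otherwise, a component containing such a row is a tree in which every coordinate has degree at least three. It has at least three leaves, and these are private rows.

In all cases at least $j/8$ private rows lie outside $B$. Each of them involves some $y\notin S$ with $v_j^*\le C_1(|v_y|+b)$, where $C_1$ depends only on $K$ and the model. A coordinate occurs in at most $D+1$ rows. With $\gamma:=1/(8D+8)$ we get
\[
v_j^*+b\le(C_1+1)\bigl(v^*_{j+\lceil\gamma j\rceil}+b\bigr).
\]
Iterate until the index reaches $\delta n$. This takes at most $\log(n/j)/\log(1+\gamma)$ steps. For $j\ge\delta n$ the claim is trivial.
\end{proof}

Let $u,v\in\CC^n$ and $\ell:=\max(\ell(u),\ell(v))$. We call $(u,v)$ \emph{$\rho$-admissible} if $\ell>0$ and
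\begin{itemize}
\item $u_j^*,v_j^*\le2(n/j)^\beta\ell$ for all $j$;
\item each of $X^Tu$ and $Xv$ has at most $\rho n$ coordinates of modulus greater than $\rho\ell$.
\end{itemize}

\begin{proposition}\label{prop:anti}
For every $\eps>0$ there are $\rho\in(0,1)$ and $n_0$ with the following property. Let $n\ge n_0$, let the digraph be typical, let $z\in K$, and let $(u,v)$ be $\rho$-admissible. Then for every colour $c$ and every $w\in\CC$, at most $\eps n_c$ arrows $x\to y$ of colour $c$ satisfy
\[
|u_x+v_y-w|\le\rho\ell.
\]
\end{proposition}

The statement is deterministic, so $u$ and $v$ may depend on the digraph. We postpone its proof to Section~\ref{sec:entropy}.

\section{The switching symmetry and the proof of Theorem~\ref{thm:sing}}

The idea is that a switching of a nearly singular matrix almost always increases the determinant, while by symmetry it is just as likely to decrease it.

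Let $K$ be a closed disc around $z$ disjoint from $\cE$. Fix a colour, of weight $a$, and choose two independent uniform arrows $e=(x\to y)$ and $e'=(x'\to y')$ of that colour. Exchanging their heads turns $X$ into
\[
X'=X-a\,pq^T,\qquad p:=\delta_x-\delta_{x'},\quad q:=\delta_y-\delta_{y'}.
\]
We have composed a uniform matching with an independent involution. Hence
\begin{equation}\label{eq:sym}
(X,X')\text{ and }(X',X)\text{ have the same law.}
\end{equation}

\subsection{The least singular value}

For each $n$ there are finitely many possible matrices $A$. Move $z$ within $K$ by at most $e^{-n}$, so that it is an eigenvalue of none of them. This does not affect (i). Put $G:=X^{-1}$, and let $C_0$ be a uniform bound for $\|X\|$. Then
\[
R(e,e'):=\frac{\det X'}{\det X}=1-a\,(G_{yx}-G_{yx'}-G_{y'x}+G_{y'x'}).
\]

\begin{lemma}\label{lem:ratio}
With probability tending to one, $|R(e,e')|>n^{-2\beta-3}\|G\|$.
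\end{lemma}

\begin{proof}
Fix $\eps>0$ and take $\rho$ from Proposition~\ref{prop:anti}. Fix a typical digraph with $n$ large. Let $e_i=(x_i\to y_i)$, for $i=1,2$, be independent copies of $e$, and set
\[
v:=G(\delta_{x_1}-\delta_{x_2}),\qquad u:=G^T(\delta_{y_1}-\delta_{y_2}),\qquad w:=G_{y_1x_1}-G_{y_2x_2}.
\]
The term $G_{y'x'}$ cancels in the difference
\begin{equation}\label{eq:diff}
R(e_1,e')-R(e_2,e')=a\,(u_{x'}+v_{y'}-w).
\end{equation}

We first show that, with probability at least $1-\eps$,
\begin{equation}\label{eq:vlarge}
\|v\|_2\ge n^{-\beta-2}\|G\|.
\end{equation}
If $\|G\|\le n^{\beta+1}$, this holds whenever $x_1\ne x_2$, because then $\|v\|_2\ge1/C_0$. Otherwise take a unit vector $f$ with $\|X^Tf\|_2=1/\|G\|<n^{-\beta-1}$. Lemma~\ref{lem:tail}, with $B=\emptyset$, gives $\ell(f)\ge\frac12n^{-\beta-1/2}$ and shows that $(f,0)$ is $\rho$-admissible. By Proposition~\ref{prop:anti}, with probability at least $1-\eps$,
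\[
n^{-\beta-2}\le\rho\,\ell(f)<|f_{x_1}-f_{x_2}|=|f^TXv|\le\|v\|_2/\|G\|.
\]
This proves \eqref{eq:vlarge}.

With probability at least $1-2\eps$, the bound \eqref{eq:vlarge} holds and the four endpoints of $e_1,e_2$ are regular. Each of $Xv$ and $X^Tu$ then vanishes outside two regular vertices. By Lemma~\ref{lem:tail} with $b=0$, the pair $(u,v)$ is $\rho$-admissible and
\[
\ell\ge n^{-\beta}v_1^*\ge n^{-2\beta-5/2}\|G\|.
\]
Put $\tau:=n^{-2\beta-3}\|G\|$. Since $e'$ is independent of $(u,v,w)$, Proposition~\ref{prop:anti} shows that \eqref{eq:diff} has modulus greater than $2\tau$ with probability at least $1-3\eps$. By the Cauchy--Schwarz inequality in $e'$,
\[
\PP\bigl(|R(e,e')|\le\tau\bigr)^2\le\PP\bigl(|R(e_1,e')|\le\tau,\ |R(e_2,e')|\le\tau\bigr)\le3\eps.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sing}(i)]
Since $\|G\|\ge1/C_0$, Lemma~\ref{lem:ratio} gives $1/|R|\le C_0n^{2\beta+3}$ with probability tending to one. By \eqref{eq:sym}, $R$ and $1/R$ have the same law, so the same bound holds for $|R|$. A second use of the lemma gives $\|G\|\le C_0n^{4\beta+6}$ with probability tending to one.
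\end{proof}

\subsection{The number of small singular values}

We now apply the symmetry to the regularised determinant
\[
\mathcal D(X):=\det(\eta^2+X^*X)=\det\begin{pmatrix}\eta&X\\-X^*&\eta\end{pmatrix}.
\]
Set
\[
\alpha_1:=\eta\,p^T(\eta^2+XX^*)^{-1}p,\quad \alpha_2:=\eta\,q^T(\eta^2+X^*X)^{-1}q,\quad \omega:=p^TX(\eta^2+X^*X)^{-1}q.
\]
A switching changes the block matrix by a matrix of rank at most two, and
\begin{equation}\label{eq:reg}
\frac{\mathcal D(X')}{\mathcal D(X)}
=\det\left[I+\begin{pmatrix}0&-a\\\bar a&0\end{pmatrix}\begin{pmatrix}\alpha_1&-\omega\\\bar\omega&\alpha_2\end{pmatrix}\right]
=|1-a\bar\omega|^2+|a|^2\alpha_1\alpha_2.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:sing}(ii)]
Take $\rho$ from Proposition~\ref{prop:anti} with $\eps=1/20$. Put $\theta:=1/(4\beta)$ and $k:=\lceil\eta^\theta n\rceil$. We may assume that $\eta$ and $1/n$ are smaller than a suitable constant. Fix a typical digraph with $N(\eta)\ge2k$. Let $\mathcal R$ be the span of the right singular vectors with singular value at most $\eta$.

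Every subspace of $\CC^n$ of dimension at least $k$ contains a non-zero vector with $v_k^*=v_1^*$. Indeed, take an extreme point of its unit ball for the supremum norm. If fewer than $k$ coordinates had modulus one, we could move in both directions along a non-zero vector of the subspace vanishing on them. Therefore $\mathcal R$ contains $k$ orthonormal vectors, each with $v_k^*=v_1^*\ge n^{-1/2}$.

Let $v$ be one of them. Since $\|Xv\|_2\le\eta$, at most $k/4$ coordinates of $Xv$ have modulus greater than
\[
b:=2\eta/\sqrt k\le2\eta^{7/8}/\sqrt n.
\]
Lemma~\ref{lem:tail} applies for $j\ge k$. At $j=k$ it gives $n^{-1/2}\le\eta^{-1/4}(\ell(v)+b)$. Hence $\ell(v)\ge\eta^{1/4}/(2\sqrt n)$ and $b\le\rho\,\ell(v)$. As $v_j^*=v_k^*$ for $j<k$, the pair $(0,v)$ is $\rho$-admissible. So with probability at least $19/20$,
\[
|v_y-v_{y'}|>\rho\,\eta^{1/4}/(2\sqrt n).
\]
By Markov's inequality, with probability at least $9/10$ this holds for at least half of the $k$ vectors. The projection of $q$ on $\mathcal R$ then has squared norm at least $\rho^2\eta^{3/4}/8$, so $\alpha_2\ge\rho^2\eta^{-1/4}/16$.

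The same argument for $X^T$ bounds $\alpha_1$. For small $\eta$, the ratio \eqref{eq:reg} therefore exceeds one with probability at least $4/5$. By \eqref{eq:sym}, its unconditional probability of exceeding one is at most $1/2$. Thus
\[
\PP\bigl(N(\eta)\ge2k\bigr)\le\tfrac58+\PP(\text{not typical})\le\tfrac34.
\]

By interlacing, a switching changes $N(\eta)$ by at most one. Reveal the arrows one at a time. The conditional laws for two choices of the next arrow are coupled by a switching, so the Doob martingale of $N(\eta)$ has increments at most one. Hence $N(\eta)$ has variance at most $Dn$, and Chebyshev's inequality gives $\EE N(\eta)\le2k+2\sqrt{Dn}$.
\end{proof}

\section{Convergence of the zeta functions and of the eigenvalues}

The two remaining theorems use only \eqref{eq:local} and the estimates of Theorem~\ref{thm:sing}.

\begin{proof}[Proof of Theorem~\ref{thm:zeta}]
Choose $0<2s_0<\min(\theta,1/(2C))$. By (ii) and \eqref{eq:local}, $\nu_z([0,\eta))\le C\eta^\theta$. So $\zeta_z$ is holomorphic for $\re s<s_0$. Summing (ii) over dyadic intervals gives, for $\eta\le1$,
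\[
\EE\int_{[n^{-C},\,\eta]}\sigma^{-2s_0}\dd\nu_{n,z}=O\bigl(\eta^{\theta-2s_0}+n^{2Cs_0-1/2}\bigr).
\]
By (i), with probability tending to one there is no mass below $n^{-C}$. The contribution of $[0,\eta]$ is thus small in probability, uniformly in $\re s<s_0$. Away from zero, \eqref{eq:local} applies, uniformly for $s$ in a compact set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:law}]
Cauchy's formula on a circle around $s=0$ gives $\zeta_{n,z}'(0)\to\zeta_z'(0)$ in probability. So for $z\notin\cE$, the potential $\frac1n\log|\det(A-z)|$ converges in probability to \eqref{eq:brown}. The eigenvalues lie in a fixed disc, so these potentials are uniformly bounded in $L^2_{\mathrm{loc}}(\CC)$. They therefore converge in probability in $L^1_{\mathrm{loc}}(\CC)$. Testing against the Laplacian of a smooth compactly supported function gives the weak convergence. Proposition~\ref{prop:tree} identifies the limit in the regular case.
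\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lift}]
The matrix is block triangular along the strongly connected components of the base. Its eigenvalue distribution and the Brown measure are the corresponding averages over the diagonal blocks. So we may assume that the base is strongly connected, with non-zero weights. It suffices to prove (i) and (ii) for almost every $z$. If the base is a point or a directed cycle, then $(A-z)^{-1}$ is uniformly bounded for each non-zero $z$ off one circle.

Otherwise, fix $z\ne0$ that is not an eigenvalue of the base. Suppose that a base vertex has in-degree or out-degree one. It carries no loop, so its diagonal block is $-zI$. The Schur complement of this block is again a shifted random lift. In its base, each path through the deleted vertex, with weights $a,a'$, has become an arrow of weight $aa'/z$. The composed permutations are still independent and uniform.

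This step uses row and column operations that are bounded and have bounded inverses. It preserves strong connectivity, the excess of arrows over vertices, and the fact that $z$ is not an eigenvalue of the base. After finitely many steps (H1)--(H3) hold. Moreover $z\notin\cE$, because the non-zero eigenvalues of $M$ are those of the base. Theorem~\ref{thm:sing} now applies, and its estimates pass back through the row and column operations.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:det}]
If $A=P_1+\dots+P_d$, then $P_d^{-1}A=A'+I$, where $A'$ is a sum of $d-1\ge2$ independent uniform permutation matrices. For $A'$ we have $\cE=\{0,d-1\}$. Apply Theorems~\ref{thm:zeta} and~\ref{thm:sing} and Proposition~\ref{prop:tree} at $z=-1$.

For $d\ge3$, the uniform $d$-regular bipartite graph is contiguous to the union of $d$ uniform perfect matchings conditioned to be disjoint \cite{Ja95,MRRW97}. This conditioning, and the one excluding loops, have probability bounded below. Both conclusions therefore transfer to the uniform digraph.
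\end{proof}

\section{Entropy and the proof of Proposition~\ref{prop:anti}}\label{sec:entropy}

It remains to prove the anti-concentration statement. We pass to a limit, where Lemma~\ref{lem:typical}(c) restricts the dependence between neighbouring values of an almost eigenvector.

\subsection{Limit laws}

Consider typical digraphs with $n\to\infty$, and vectors $u,v$ whose coordinates have tight empirical laws. Types with $\pi_t=0$ do not contribute to the limits below, and we discard them.

At a uniform vertex $x$ of type $t$, record $U=u_x$ and $V=v_x$. Record also the values $U_i$ of $u$ at the tails of the incoming arrows, and the values $V_j$ of $v$ at the heads of the outgoing arrows. Write $\bU=(U,(U_i)_i)$ and $\bV=(V,(V_j)_j)$. Let $c_i^-$ and $c_j$ be the colours of these arrows.

Along a subsequence, the law of $(\bU,\bV)$ converges for every $t$, and the subscript $t$ now refers to this limit. The law of $(u_x,v_y)$ on a uniform arrow $x\to y$ of colour $c$ then converges to a law $\Lambda_c$, with marginals $\mu_c'$ and $\mu_c$. Counting arrows at either end gives
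\begin{equation}\label{eq:mix}
m_c\Lambda_c=\sum_t\pi_t\sum_{j:\,c_j=c}\Law_t(U,V_j)=\sum_t\pi_t\sum_{i:\,c_i^-=c}\Law_t(U_i,V).
\end{equation}
In particular $\mu_c=\sum_tw_{ct}\Law_t(V)$. The laws $\mu_c$, $\Law_t(V)$ and $\Law_t(V_j)$ are all bounded by a constant multiple of $\bar\mu:=\sum_t\pi_t\Law_t(V)$.

Let $\psi,\varphi$ be Borel partitions of $\CC$, viewed as maps to their sets of cells. Label $x\to y$ by $(\psi u_x,\varphi v_y)$. Lemma~\ref{lem:typical}(c) gives
\begin{equation}\label{eq:ent}
\sum_t\pi_tH_t(\psi\bU,\varphi\bV)\ge\sum_cm_cH\bigl((\psi\times\varphi)\Lambda_c\bigr).
\end{equation}
This holds first for finite partitions whose cells have null boundary. It extends by approximation to all finite Borel partitions, and then by truncation to countable partitions of finite entropy.

Let $\mathcal K_t(\varphi)$ be the relative entropy of $\Law_t((\varphi V_j)_j)$ with respect to $\bigotimes_j\varphi\mu_{c_j}$. By \eqref{eq:mix},
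\[
\sum_t\pi_tH_t((\varphi V_j)_j)=\sum_cm_cH(\varphi\mu_c)-\sum_t\pi_t\mathcal K_t(\varphi).
\]
Taking $\psi$ trivial in \eqref{eq:ent}, we obtain
\begin{equation}\label{eq:KL}
\sum_t\pi_t\mathcal K_t(\varphi)\le\sum_t\pi_tH_t\bigl(\varphi V\mid(\varphi V_j)_j\bigr).
\end{equation}

\begin{lemma}\label{lem:01}
Let $S$ be a Borel set such that, almost surely for every type, $V\in S$ if and only if all $V_j\in S$. Then $\bar\mu(S)\in\{0,1\}$.
\end{lemma}

\begin{proof}
For the partition $\{S,\CC\setminus S\}$ the right side of \eqref{eq:KL} vanishes. So the numbers $p_c:=\mu_c(S)$ satisfy $p_c=\sum_tw_{ct}\prod_jp_{c_j}$. By (H1), $\max_cp_c\le(\max_cp_c)^2$, and the maximum is $0$ or $1$. If $p_c=1$ and $Q_{cc'}>0$, then $p_{c'}=1$. By (H3), the $p_c$ are all $0$ or all $1$.
\end{proof}

\begin{lemma}\label{lem:exp}
There is $\kappa>0$ such that, in a typical digraph with $n$ large, every set $Z$ of vertices receives at least $\kappa\min(|Z|,n-|Z|)$ arrows from its complement.
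\end{lemma}

\begin{proof}
If $Z$ or its complement has at most $\delta_0n$ elements, (H1) and Lemma~\ref{lem:typical}(a) give the bound with constant $6/7$. So if the lemma fails, there are sets $Z_0$ with $\delta_0n\le|Z_0|\le(1-\delta_0)n$ that receive $o(n)$ arrows from outside.

Let $Z_{k+1}$ be the set of tails of the arrows ending in $Z_k$. We have $|Z_1\setminus Z_0|=o(n)$ and $|Z_{k+1}\setminus Z_k|\le D|Z_k\setminus Z_{k-1}|$. So for fixed $k$, the set $Z_k$ receives $o(n)$ arrows from outside. Also $|Z_{k+1}|\ge|Z_k|/D$. The bound for small sets then shows by induction that $|Z_k|\ge\delta_0n$ for large $n$.

For each fixed $L$, some $k<L$ has $|Z_k|-|Z_{k+1}|\le n/L$. Letting $L$ grow slowly, we find $k=k(n)$ with
\[
|Z_k\triangle Z_{k+1}|=o(n),\qquad \delta_0n\le|Z_k|\le(1-\delta_0+o(1))n.
\]
Let $v$ be the indicator of the complement of $Z_k$. For all but $o(n)$ vertices $x$, we have $v_x=1$ exactly when $v=1$ at all out-neighbours of $x$. This contradicts Lemma~\ref{lem:01} with $S=\{1\}$.
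\end{proof}

\subsection{Proof of Proposition~\ref{prop:anti}}

Suppose that the statement fails for some $\eps$. Take counterexamples with $n\to\infty$ and $\rho\to0$, scaled so that $\ell=1$. The tail bounds make the laws tight, and so the numbers $w$ stay bounded. Pass to a subsequence on which the colour $c$ is fixed and $z$, $w$ and the laws converge. In the limit $z\notin\cE$, and almost surely
\begin{equation}\label{eq:eigen}
zV=\sum_ja_{c_j}V_j,\qquad zU=\sum_ia_{c_i^-}U_i.
\end{equation}
The variables $U,V$ do not both vanish almost surely, because $\ell=1$. Moreover,
\begin{equation}\label{eq:atom}
\Lambda_c\{(\xi',\xi):\xi'+\xi=w\}\ge\eps.
\end{equation}

Let $\varphi_h$ be the partition into dyadic squares of side $2^{-h}$. The limit laws have polynomially decaying tails, so $\varphi_h$ has finite entropy for all of them. Below, $O(1)$ means bounded independently of $h$. We use the standard fact that relative entropies of the discretised laws increase to those of the laws themselves as $h\to\infty$.

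\medskip\noindent\emph{Step 1: absolute continuity.}
By \eqref{eq:eigen}, the cells of all but one component of $\bV$ leave $O(1)$ possibilities for the cell of the remaining one. So \eqref{eq:KL} gives $\mathcal K_t(\varphi_h)=O(1)$. Thus $\Law_t((V_j)_j)$ has finite relative entropy with respect to $\bigotimes_j\mu_{c_j}$, and is absolutely continuous with respect to it.

\medskip\noindent\emph{Step 2: either $V=0$ or $\bar\mu$ has no atoms.}
Let $S$ be the countable field generated by $z$, the weights and the atoms of $\bar\mu$. Under the product measure, the event that some $V_j\notin S$ while $\sum_ja_{c_j}V_j\in S$ is null. Indeed, once the other variables are fixed, it confines $V_j$ to a countable set containing no atom. By Step~1, Lemma~\ref{lem:01} applies to $S$. If $\bar\mu(S)=0$, there are no atoms.

Suppose that $\bar\mu(S)=1$. A finite set carries nearly all of the law of $(V_j)_j$, and for large $h$ its points lie in distinct cells. So $\varphi_hV$ can be guessed from $(\varphi_hV_j)_j$ with error probability tending to zero. There are only $O(1)$ candidates, so by Fano's inequality the right side of \eqref{eq:KL} tends to zero. Hence the $V_j$ are independent, with laws $\mu_{c_j}$.

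Regard these laws as vectors in $\ell^2(S)$. For probability vectors, $\|\lambda*\lambda'\|_2\le\|\lambda\|_2$. Equality forces $\lambda'$ to be a point mass, by strict convexity and because $\lambda$ is invariant under no non-zero translation.

Choose a colour $\hat c$ maximising $\|\mu_{\hat c}\|_2$. The law $\mu_{\hat c}$ is a mixture of convolutions of at least two dilated laws $\mu_{c_j}$. All the resulting inequalities must be equalities. So $\mu_{c'}$ is a point mass whenever $Q_{\hat cc'}>0$, and then $c'$ is again a maximiser. By (H3), every $\mu_{c'}$ is a point mass, at $\xi_{c'}$ say. Averaging \eqref{eq:eigen} gives $z\xi=M\xi$. Since $z\notin\cE$, we get $\xi=0$ and $V=0$.

\medskip\noindent\emph{Step 3: all components of $\bV$ have the same entropy, up to $O(1)$.}
From now on, entropies and mutual informations refer to variables discretised by $\varphi_h$. Put $\iota(\xi):=-\log\bar\mu(\varphi_h\xi)$. Fix $t$ and $j$, and view
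\[
F:=(\iota(V_j)-\iota(V))^+
\]
as a function of the outgoing values, through \eqref{eq:eigen}. We have $e^F\le1+\bar\mu(\varphi_hV)/\bar\mu(\varphi_hV_j)$.

Fix the other outgoing values and integrate $V_j$ against $\mu_{c_j}\le C\bar\mu$. Each cell of $V$ arises from $O(1)$ cells of $V_j$, so the integral of $e^F$ is $O(1)$. For probability measures $P,P_0$ one has
\[
\EE_PF\le\mathrm{KL}(P\,\|\,P_0)+\log\EE_{P_0}e^F,
\]
where $\mathrm{KL}$ is relative entropy. Together with Step~1, this gives $\EE_tF=O(1)$.

Lemma~\ref{lem:exp} passes to the limit, first for sets with null boundary and then for every Borel set $Z$:
\[
\sum_t\pi_t\sum_j\PP_t(V_j\in Z,\ V\notin Z)\ge\kappa\min\bigl(\bar\mu(Z),1-\bar\mu(Z)\bigr).
\]
Take $Z=\{\iota>r\}$ and integrate over $r$. If $H_*$ is a median of $\iota$ under $\bar\mu$, we obtain $\int|\iota-H_*|\dd\bar\mu=O(1)$. A law $\lambda\le C\bar\mu$ has entropy within $\log C$ of $\int\iota\dd\lambda$. So every component of $\bV$ has entropy $H_*+O(1)$.

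\medskip\noindent\emph{Step 4: the two ends of an arrow have finite mutual information.}
Let $I_c$ be the discretised mutual information of $\Lambda_c$, and put $\mathcal I:=\sum_cm_cI_c$. For each type set
\[
I_t^0:=I_t(U;V),\qquad I_t^+:=\sum_jI_t(U;V_j),\qquad I_t^-:=\sum_iI_t(U_i;V).
\]
The entropy of a finite mixture is the average of the entropies, up to $O(1)$. Hence \eqref{eq:mix} gives $\sum_t\pi_tI_t^\pm=\mathcal I+O(1)$.

By \eqref{eq:eigen}, subadditivity and concavity, $\sum_t\pi_tH_t(\bV)\le\sum_cm_cH(\mu_c)+O(1)$. The same holds for $\bU$ and $\mu_c'$. Comparing with \eqref{eq:ent} gives
\begin{equation}\label{eq:upper}
\sum_t\pi_tI_t(\bU;\bV)\le\mathcal I+O(1).
\end{equation}

For a lower bound, let $k\ge3$ be the number of components of $\bV$. By Steps~1 and~3, $(V_j)_j$ has entropy $(k-1)H_*+O(1)$. So does any list $Y$ of $k-1$ components of $\bV$, since it determines the last one up to $O(1)$ cells. Thus $H_t(Y)=\sum_lH_t(Y_l)+O(1)$. Subadditivity of conditional entropy now gives
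\[
I_t(U;\bV)\ge I_t(U;Y)\ge\sum_lI_t(U;Y_l)-O(1).
\]
Average over the omitted component, and repeat the argument for $\bU$:
\[
I_t(U;\bV)\ge\tfrac23(I_t^0+I_t^+)-O(1),\qquad I_t(\bU;V)\ge\tfrac23(I_t^0+I_t^-)-O(1).
\]
By the chain rule,
\begin{align*}
I_t(\bU;\bV)&\ge I_t(U;\bV)+I_t(\bU;V\mid U)\\
&=I_t(U;\bV)+I_t(\bU;V)-I_t^0\ \ge\ \tfrac23(I_t^++I_t^-)-O(1).
\end{align*}
With \eqref{eq:upper}, this yields $\frac43\mathcal I\le\mathcal I+O(1)$. So $\mathcal I$ is bounded as $h\to\infty$, and $\Lambda_c$ is absolutely continuous with respect to $\mu_c'\otimes\mu_c$.

\medskip
By Step~2 and its counterpart for $U$, at least one of $\mu_c'$ and $\mu_c$ has no atoms. The set $\{\xi'+\xi=w\}$ is then null for their product, and hence for $\Lambda_c$. This contradicts \eqref{eq:atom}.\hfill$\square$

\end{document}
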